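# Replica symmetry breaking and clustering of states throughout a one-dimensional spin-glass phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the one-dimensional Ising spin glass with Gaussian power-law interactions has no replica-symmetric ordered phase in zero field. For every exponent $1/2<\sigma<1$ and every positive temperature, the modulus of the overlap cannot concentrate on a nonzero value. Spin-glass order and replica symmetry breaking therefore occur at exactly the same temperatures, in both the mean-field and the non-mean-field regime. At each of these temperatures phase space has infinitely many components with positive probability. Earlier proofs of replica symmetry breaking in this model require the temperature to be close to zero.

---

In Parisi's solution of the mean-field spin glass [1], replica symmetry breaking (RSB) sets in together with spin-glass order, and the modulus of the overlap $q$ of two replicas stays random in the thermodynamic limit. The droplet picture [2] and the chaotic-pairs picture [3] describe instead an ordered phase in which $|q|$ has a single nonzero value.

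The chain of Kotliar, Anderson and Stein [4], whose couplings decay as $r^{-\sigma}$, is a standard test of these pictures. Katzgraber and Hartmann [5] simulated it in the non-mean-field regime $\sigma>2/3$. They found signs of ultrametricity, and a number of phase-space components that grows with system size below the critical temperature.

Order at low temperature for $1/2<\sigma<1$ has since been proved by Franz [6] and by Okuyama and Ohzeki [7]. Franz, Parisi and Ricci-Tersenghi [8] proved RSB for all these exponents at sufficiently low temperature. Their argument fixes a large length and then takes $T$ small. It leaves open a replica-symmetric ordered phase between that region and the paramagnet.

In this work we exclude such a phase. For every $1/2<\sigma<1$ and **every** $T>0$, along any sequence of sizes $L\to\infty$,

$$\liminf \mathbb E\langle q^2\rangle>0\quad\Longrightarrow\quad\liminf\big[\mathbb E\langle q^2\rangle-(\mathbb E\langle|q|\rangle)^2\big]>0 .$$

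We borrow the final strategy of Ref. [8]: tune the couplings of "marked" pairs, and show by induction on scales that marks flip in large groups. There the marks are pairs of Ising spins near $T=0$. At a fixed temperature two new ingredients are needed.

First, we show that replica-symmetric order would give each large block a macroscopic variable, selected by the block's internal bonds alone. These variables form a system whose effective temperature tends to zero. Second, we prove the growth of groups for these variables, which are continuous and have an unknown background interaction.

## Model.—

The Hamiltonian is

$$\mathcal H=-\sum_{i<j}J_{ij}S_iS_j,\qquad J_{ij}=c(\sigma)\frac{\epsilon_{ij}}{r_{ij}^{\sigma}},\qquad r_{ij}=\frac L\pi\sin\frac{\pi|i-j|}{L}.$$

Here $S_i=\pm1$, the $\epsilon_{ij}$ are independent standard Gaussians, and $c(\sigma)$ is fixed by $\sum_j\mathbb EJ_{ij}^2=1$. Brackets denote the Gibbs average and $\mathbb E$ the disorder average. For two replicas let $q_W=|W|^{-1}\sum_{i\in W}S_i^1S_i^2$, and let $q$ be the overlap of the whole ring.

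Fix $1/2<\sigma<1$ and $T>0$, and put $\gamma=1-\sigma$. Constants $c,C$ may depend on constants fixed earlier, but never on length scales.

A *window* is one of the $L$ cyclic intervals of a given length. Let $f(d)$ be the variance of $J_{ij}/T$ at separation $d\le D=\lfloor L/2\rfloor$. Following Ref. [6], set

$$\omega_j=j^2[f(j-1)-2f(j)+f(j+1)]\quad(2\le j<D),$$

$$\omega_D=D^2[f(D-1)-f(D)],\qquad \omega_L=Lf(D),$$

and set the other weights to zero. Give each window $W$ its own independent bonds, of variance $\omega_W/|W|^2$ on every pair, where $\omega_W=\omega_{|W|}$. Their sum has variance $f$.

All weights are nonnegative. Moreover $\omega_j\asymp j^{-2\sigma}$ for $2\le j<D$, $\omega_D=O(L^{1-2\sigma})$ and $\omega_L\asymp L^{1-2\sigma}$. We use only these properties, so the proof also covers the arc distance of Refs. [6,8].

## Technical details.—

We quote three results on models with independent centered Gaussian bonds and fields. Variances include the factor $T^{-2}$.

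*Concavity.* The quantity $\mathbb E\log Z$ is jointly concave in all bond and field variances. This is due to Pei; see [6, Lemma 6] for a proof.

*Locking.* If the variances are translation invariant and those of the bonds are at least $c\,d^{-2\sigma}$, then

$$\mathbb E\langle(q_W-q)^2\rangle\le C|W|^{-\gamma}.\tag{1}$$

This is [6, Lemma 4 and Eqs. (13), (14)]. That lemma holds for every translation-invariant profile, and the passage to Eq. (14) there uses only the stated lower bound.

*Guerra's bound.* Choose $\bar q\in(0,1]$ and weights $0\le\omega'_W\le\omega_W$, and put $t_i=\sum_{W\ni i}\omega_W'/|W|$. To *replace* these weights, lower $\omega_W$ by $s\omega'_W$ and add fields of variance $s\bar qt_i$, with $s$ going from 0 to 1. Let

$$P(s)=\mathbb E\log Z_s+\tfrac s4(1-\bar q)^2\sum_W\omega'_W .$$

Gaussian differentiation gives

$$P'(s)=\tfrac14\sum_W\omega_W'\,\mathbb E\langle(q_W-\bar q)^2\rangle_s,\tag{2}$$

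which is nonincreasing in $s$ by concavity. Guerra's bound [9], in the form [6, Eq. (17)], states that for $0<\mu<1$

$$\mathbb E\log Z_0\le\mu^{-1}\mathbb E\log\mathbb E'Z_1^\mu+\tfrac14\big[(1-\bar q)^2-\mu\bar q^2\big]\sum_W\omega_W'.\tag{3}$$

Here $\mathbb E'$ averages the added fields. The interpolation proving (3) allows any additional energy that is independent of the replaced bonds.

From now until the theorem we assume, for a contradiction:

**(RS)** Along some sequence $L\to\infty$, $|q|\to\bar q>0$ in probability.

**Lemma 1.** *For all $k,\ell$ and large $L$ in this sequence there is a translation-invariant test model with the following properties. Its weights are $\omega_j$ for $j\le k\ell$ and $\omega_j/2$ for $j>k\ell$. Its field variance is $\tau\asymp(k\ell)^{1-2\sigma}$. It satisfies*

$$\mathbb E\langle(q_W-\bar q)^2\rangle\le C\min(|W|,k\ell)^{-\gamma}.\tag{4}$$

*Proof.* By the Dovbysh–Sudakov representation [10], a limiting overlap array consists of scalar products of samples from a random measure on a Hilbert space. By (RS), any two points of the support, equal or not, have scalar product $\pm\bar q$. The support is therefore two opposite points, whose weights are equal by spin reversal.

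Add fields of variance $K/L$. This Gaussian tilt acts continuously on laws of overlap arrays [10, Ch. 1]. Hence $\mathbb E\langle(q-\bar q)^2\rangle$ tends to $2\bar q^2\,\mathbb E\cosh^{-2}(\sqrt{K\bar q}\,\mathsf N)$, where $\mathsf N$ is standard normal. Letting $K\to\infty$ slowly gives $q\to\bar q$ with a vanishing field variance.

Now replace half the weight of every window longer than $k\ell$. At $s=0$ each expectation in (2) is at most $C(k\ell)^{-\gamma}$, by (1). At $s=1$ each is at least $\mathbb E\langle(q-\bar q)^2\rangle$, by Jensen's inequality. Monotonicity of (2) bounds this last quantity by $C(k\ell)^{-\gamma}$. Applying (1) to the new model gives (4). ∎

We work in the test model and write $\omega_W$ for its weights.

## Analysis details.—

We first construct the block variables. The next lemma is where boundedness of the Ising spins gives a strict gain. Ref. [6, Lemma 8] uses boundedness similarly for a weak tilt, whereas we need a strong one.

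**Lemma 2.** *Let $\varphi\le\Phi$ be smooth convex functions of a standard Gaussian vector $Y$. Suppose their $i$th partial derivatives have modulus at most $\sqrt{\pi_i}$, where $\pi_i>0$ and $\sum\pi_i=1$. Let $\Pi$ project on the top $R$ eigenvectors of $\mathbb E\nabla\Phi\nabla\Phi^{\mathsf T}$, and suppose $R|\Pi\nabla\varphi|\le\Phi-\varphi$. Consider any sequence with $R\to\infty$ and $|\nabla\Phi|^2\to\bar q$ in probability. For each fixed large even $K$,*

$$\limsup\big[K^{-1}\log\mathbb Ee^{K\varphi}-\mathbb E\Phi\big]\le\frac{K\bar q}4-\frac{cK}{\log K}+C,$$

*where $c,C>0$ depend only on $\bar q$.*

*Proof.* Tensor norms are Hilbert–Schmidt norms, and $o(1)$ is at fixed $K$.

*Step 1: no preferred direction.* Put $\psi=\max(\varphi,\mathbb E\Phi)$ and $U=(\Phi-\mathbb E\Phi)_+$. Poincaré's inequality gives $\mathbb EU^2\le1$, so $\mathbb E\psi\le\mathbb E\Phi+1$. Where $\nabla\psi\ne0$ we have $\Phi-\varphi\le U$. Convexity therefore gives, for every vector $e$ and every $\theta>0$,

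$$e\cdot\nabla\psi(Y)\le\theta^{-1}\big[(\Phi(Y+\theta e)-\Phi(Y))_++U\big].\tag{5}$$

If $e$ is a unit vector with $\Pi e=0$, then $\mathbb E(e\cdot\nabla\Phi)^2\le1/R$. Bounded Gaussian shifts have densities bounded in $L^2$, so the first term of (5) tends to zero in mean. Use $\pm e$ and then let $\theta\to\infty$. Since also $|\Pi\nabla\psi|\le U/R$, we obtain

$$\sup_{|e|=1}\mathbb E(e\cdot\nabla\psi)^2\to0 .$$

Call a bounded vector field with this property *diffuse*.

Write $Y=B_1$ for a Brownian motion $B$, and define

$$\psi_s(y)=K^{-1}\log\mathbb Ee^{K\psi(y+B_1-B_s)},\qquad s_1=1-K^{-2},\qquad a=\nabla\psi_{s_1}.$$

Then $a(B_{s_1})$ is a conditional average of $\nabla\psi$, with a density whose conditional second moment is at most $e^2$. Thus $a$ is diffuse and $|a_i|\le\sqrt{\pi_i}$. Bessel's inequality for Hermite coefficients and the quotient rule give $\|\nabla a\|\le CK$ and $\|\nabla^2a\|\le CK^2$.

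Finally apply (5) with $e=a/|a|$, shifting only the increment $B_1-B_{s_1}$. This gives $|a|^2\le\bar q+o(1)$ in probability.

*Step 2: weakly correlated arguments.* Let $X,X'$ have the law of $B_{s_1}$ and correlation $\chi$. Put $p=K^3$ and $\mathcal N(\chi)=\|a(X)\cdot a(X')\|_{L^p}$. We claim that for some $\eta=\eta(\bar q)>0$,

$$\mathcal N(\chi_1)\le\chi_1\bar q(1-\eta)+o(1),\qquad\chi_1=K^{-17}.\tag{6}$$

Write $X=\xi+x$ and $X'=\xi'+x$, where $x$ has variance $\chi_1s_1$ and $\xi,\xi'$ have variance $v=(1-\chi_1)s_1$. Let $\bar a(\xi)=\mathbb E_xa(\xi+x)$ and $A=\nabla\bar a(\xi)$.

Two uses of the Gaussian $L^p$ Poincaré inequality [11] bound $a(X)-\bar a-Ax$ by $Cp\chi_1K^2$ in $L^{2p}$. The $L^{2p}$ norm of $Ax$ is at most $CK\sqrt{p\chi_1}$. The product of a diffuse field with an independent bounded vector tends to zero. Hence

$$a(X)\cdot a(X')=Ax\cdot A'x+O(\chi_1/K)+o(1)\quad\text{in }L^p.$$

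For deterministic matrices $M$ with $\|M\|=1$, diffuseness gives $\mathbb E|M^{\mathsf T}a|^2\to0$ uniformly. Bessel's inequality in $x$ then gives $\mathbb E\|M^{\mathsf T}A\|^2\to0$. In particular $A^{\mathsf T}A'\to0$, so

$$Ax\cdot A'x=\chi_1s_1\operatorname{tr}A^{\mathsf T}A'+o(1).$$

The bound $\mathbb E(u\cdot\xi/v-\operatorname{div}u)^2\le\mathbb E|u|^2/v+\mathbb E\|\nabla u\|^2$, applied to $u=M^{\mathsf T}\bar a$, also gives

$$\operatorname{tr}M^{\mathsf T}A=\bar a\cdot M\xi/v+o(1).$$

Split $M=M_1+M_2$ according to whether its singular values exceed a small $\varepsilon$. The part $M_1$ has bounded rank and contributes $o(1)$. For $M_2$,

$$\frac{\bar a\cdot M_2\xi}{\sqrt v}\le\frac{|\bar a|^2}{2\sqrt{\bar q}}+\max_{|b_i|\le\sqrt{\pi_i}}\Big(\frac{b\cdot M_2\xi}{\sqrt v}-\frac{|b|^2}{2\sqrt{\bar q}}\Big).$$

The maximum has variance at most $\varepsilon^2$. If $\beta_i$ are the row norms of $M$, its mean is at most

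$$\frac{\sqrt{\bar q}}2-\frac1{2\sqrt{\bar q}}\sum_i\pi_i\,\mathbb E\Big(\sqrt{\bar q\beta_i^2/\pi_i}\,|\mathsf N|-1\Big)_+^2\le\frac{\sqrt{\bar q}}2-\eta_0 .$$

Here $\eta_0=\mathbb E(\sqrt{\bar q}|\mathsf N|-1)_+^2/(2\sqrt{\bar q})>0$, and we used convexity of $t\mapsto(\sqrt t-1)_+^2$. Thus $\operatorname{tr}M^{\mathsf T}A\le(\sqrt{\bar q}-\eta_0)/\sqrt v+o(1)$ in probability.

Project $A$ on the eigenvectors of $\mathbb E\,A\otimes A$ with eigenvalue at least $\varepsilon$. Their number is bounded, so a finite net gives the same bound for the norm of the projection. The complementary part contributes at most $C\varepsilon K^2$ in mean square to $\operatorname{tr}A^{\mathsf T}A'$. Therefore

$$|\operatorname{tr}A^{\mathsf T}A'|\le(\sqrt{\bar q}-\eta_0)^2/v+o(1)$$

in probability. Since $A$ is bounded, (6) follows for large $K$.

*Step 3: interpolation.* The Hermite expansion of $a^{\otimes p}$ shows that $\mathcal N(\chi)^p$ is a power series with nonnegative coefficients. So $\log\mathcal N$ is increasing and convex in $\log\chi$. Together with (6) and $\mathcal N(1)\le\bar q+o(1)$, this gives

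$$\int_0^1\mathcal N(\chi)\,d\chi\le\chi_1+\bar q\int_0^1\chi(1-\eta)^{\log\chi/\log\chi_1}d\chi+o(1)\le\frac{\bar q}2-\frac c{\log K}+o(1).$$

By Itô's formula,

$$K^{-1}\log\mathbb Ee^{K\psi}-\mathbb E\psi=\frac K2\int_0^1\mathbb E|\nabla\psi_s(B_s)|^2ds .$$

For $s\le s_1$, the gradient is a conditional average of $a(B_{s_1})$, with a density of conditional second moment at most $e^{2K^2}$. Take two independent continuations and apply Hölder's inequality. The integrand is then at most $e^{4K^2/p}\mathcal N(s/s_1)$. For $s>s_1$ it is at most 1. The lemma follows. ∎

Cut the ring into *blocks* of $\ell$ consecutive sites. The fewer than $\ell$ leftover sites do not affect free energies per block as $L\to\infty$. Let $J_b^0$ denote the bonds of the windows contained in block $b$.

**Lemma 3.** *There is $c_1>0$ such that, for large $k,\ell$ and then large $L$, each block has a vector $e_b=e(J_b^0)$ with $|e_b|^2=1/\ell$ for which*

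$$\zeta_b(S)=\sum_{i\in b}e_{b,i}S_i\quad\text{satisfies}\quad\mathbb E\langle|\zeta_b|\rangle\ge c_1 .$$

*Proof.* Replace all windows that are not contained in a block. The blocks become independent, with field variances $v_i=\bar qt_i+\tau$. Put

$$\lambda=\sum_{i\in b}t_i\asymp\ell^{2\gamma},\qquad\lambda'=\sum_{i\in b}v_i=\bar q\lambda\,[1+O(k^{1-2\sigma})].$$

By (4), the derivative (2) per block is at most

$$C\sum_{j\le\ell}j^{1-2\sigma-\gamma}+C\ell^{2-2\sigma-\gamma}\le C\sqrt\lambda\qquad(0\le s\le1).\tag{7}$$

Let $\hat S_i=\sqrt{v_i/\lambda'}\,S_i$. Write the log partition function of a decoupled block as $\sqrt{\lambda'}\,\Phi(Y)$, where $Y$ is the vector of standardized fields. Then $\nabla\Phi=\langle\hat S\rangle$.

We check that $|\nabla\Phi|^2\to\bar q$ as $k,\ell\to\infty$. By (7) at $s=1$, the sum $\sum_{i\in b}t_i(S_i^1S_i^2-\bar q)$ has mean $o(\lambda)$. A window of length at most $n\ell$ has at most $n+3$ independent pieces. Their standard deviations sum to at most $n+3$ times that of the whole. By (7), these windows contribute $o(\lambda)$ to the standard deviation of the block sum, for each fixed $n$. Longer windows contribute $O(n^{1-2\sigma}\lambda)$. Letting $n\to\infty$ proves the assertion.

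At fixed $J_b^0$ define $\Pi$ as in Lemma 2. Subtract the penalty $R\sqrt{\lambda'}|\Pi\hat S|$ from the Gibbs exponent in every block. Let $\sqrt{\lambda'}\varphi$ be the penalized log partition function of a decoupled block. Jensen's inequality gives $R|\Pi\nabla\varphi|\le\Phi-\varphi$.

In the test model, the penalty lowers $\mathbb E\log Z$ per block by at most $R\sqrt{\lambda'}\,\mathbb E\langle|\Pi\hat S|\rangle$. Bound the unpenalized value from below by (7). Bound the penalized value from above by (3) with $\mu=K/\sqrt{\lambda'}$, using Jensen's inequality to include the original fields in $\mathbb E'$. The result is

$$R\,\mathbb E\langle|\Pi\hat S|\rangle\ge\frac{K\bar q}4-C-\mathbb E\big[K^{-1}\log\mathbb E_Ye^{K\varphi}-\mathbb E_Y\Phi\big]-o(1).$$

The bracket never exceeds $K/2$, so Lemma 2 can be averaged over $J_b^0$. Fix $K$ large and then $R$ large. The right side is then at least 1 for all large $k,\ell$. One of the $R$ eigenvectors, say $e$, has $\mathbb E\langle|e\cdot\hat S|\rangle\ge R^{-2}$.

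At distance $d$ from the outside of the block, $t_i\le Cd^{1-2\sigma}$. Deleting a sufficiently small fixed fraction of sites at both ends therefore changes $e\cdot\hat S$ by at most $R^{-2}/2$. The remaining coefficient vector has squared norm at most $C/\ell$. Rescale it to obtain $e_b$. ∎

**The effective model.** Consider $k$ consecutive blocks. Windows longer than $\ell$ give each pair of sites in blocks $b,b'$ a variance of at least $c[\ell(1+|b-b'|)]^{-2\sigma}$, independently of the vectors $e_b$. Extract this much variance and project it on $e_b\otimes e_{b'}$. When $b=b'$, first add dummy diagonal bonds, which do not change the Gibbs measure. Likewise project part of the fields on $e_b$.

With $\Lambda=c\ell^\gamma$, the Gibbs exponent becomes $H_0(S)+\Lambda G_g(\zeta(S))$, where

$$G_g(y)=\sum_{b\le b'}\frac{g_{bb'}\,y_by_{b'}}{(1+|b-b'|)^{\sigma}}+k^{1/2-\sigma}\sum_bg_b^0y_b .$$

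The coordinates of $g$ are independent standard Gaussians, independent of $H_0$ and the $e_b$.

Divide $[-1,1]^k$ into cubes of side $1/\Lambda$. Choose a point $y$, called a *state*, in each cube that contains some $\zeta(S)$. Let $e^{\Lambda V(y)}$ be the sum of $e^{H_0(S)}$ over that cube. Call $V(y)+G_g(y)$ the *value* of $y$. The *ground state* $z$ maximizes the value, and the *gap* $\Delta(y)$ is the value of $z$ minus that of $y$.

There are at most $(3\Lambda)^k$ states. As $\ell\to\infty$ at fixed $k$, the Gibbs measure therefore concentrates on states of vanishing gap, uniformly for bounded $g$. We let $k\to\infty$, with $\ell$ and then $L$ so large that errors vanishing at fixed $k$ are smaller than every power of $1/k$. We omit such errors from the estimates.

The next lemma is a Gaussian version of the Alexandrov–Bakelman–Pucci contact argument.

**Lemma 4.** *Let finitely many states have values $V(y)+g\cdot X(y)$, where $X(y)\in[-a,a]^n$ and $g$ is standard Gaussian. Except with probability $4han$, all states satisfy $\Delta(y)\ge h|X(y)-X(z)|^2$.*

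*Proof.* Merge states with the same $X$. Let $\mathcal C_X$ be the set of $g$ for which $X$ maximizes $V+h|X|^2+g\cdot X$. On $\mathcal C_X+2hX$ the desired inequality holds with maximizer $X$. These sets are disjoint. Their total probability is $\mathbb E\exp(-2hg\cdot X-2h^2|X|^2)$, with $X$ the maximizer of the modified problem. This is at least $1-4han$ when $ha\le1$, and otherwise there is nothing to prove. ∎

Applied to the linear terms of $G_g$, Lemma 4 shows that $\zeta(S)-z\to0$ in probability at fixed $k$. Below, $|y|_I^2=\sum_{b\in I}y_b^2$, and $[\,\cdot\,]_I$ is the average over the blocks of $I$.

**Lemma 5.** *For any interval $I$ of $n\le k$ blocks, $\Lambda\,\mathbb E\langle|\zeta^1-\zeta^2|_I^4\rangle\le Cn^{2-\gamma}$.*

*Proof.* Let $\Gamma$ be the thermal covariance matrix of $\zeta$ on $I$. The thermal variance of $q_W$ is at least $|W|^{-2}$ times the squared Hilbert–Schmidt norm of the spin covariance on $W$. The vectors $\sqrt\ell\,e_b$ are orthonormal, so (4) gives $\mathbb E\operatorname{tr}\Gamma^2\le Cn^{2-\gamma}/\Lambda$.

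Put $\Lambda_1=\Lambda k^{1/2-\sigma}$ and $\partial_b=\Lambda_1^{-1}\partial/\partial g_b^0$. Then

$$\langle|\zeta^1-\zeta^2|_I^4\rangle=12\operatorname{tr}\Gamma^2+\sum_{b,b'\in I}\Big[2\partial_b^2\Gamma_{b'b'}+4\partial_b(\langle\zeta_b\rangle\Gamma_{b'b'})-4\partial_{b'}(\langle\zeta_b\rangle\Gamma_{bb'})\Big].$$

Since $\mathbb E\Gamma_{bb}\le1/\Lambda_1$, the second and third cumulants tend to zero in $L^2$. One integration by parts shows that the sum has mean $o(1/\Lambda)$ at fixed $k$. ∎

**Lemma 6.** *Let $U$, of diameter $d_U$, be a union of $J$ disjoint cells, each with $m$ blocks and diameter $O(m)$. Summing over cells, define*

$$Q_z(y)=\Big(J^{-1}\sum_I[z^2]_I^2\Big)\min_t\sum_I\big([zy]_I-t[z^2]_I\big)^2 .$$

*Except with probability $C(hJm^{-\gamma}+h^2d_U^{2\sigma})$, all states satisfy*

$$\sum_I\big([y^2]_I-[z^2]_I\big)^2\le\Delta(y)/h,\qquad Q_z(y)\le\Delta(y)/h.\tag{8}$$

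*Proof.* The first bound follows from Lemma 4 with $X_I=\sqrt m\,[y^2]_I$, since $\gamma<1/2$.

For the second, write

$$Q_z(y)=J^{-1}\sum_{I<I'}\big([z^2]_{I'}[zy]_I-[z^2]_I[zy]_{I'}\big)^2.$$

This equals $G_{v(z)}(y)$ for a vector $v(z)$ that is polynomial in $z$. Its coefficients are $O(m^{-2})$ inside cells and $O(J^{-1}m^{-2})$ between cells, so $|v|^2\le Cd_U^{2\sigma}$.

If $z$ is the ground state at $g+hv(z)$, then it is the ground state at $g$ and the second bound holds. Translating each ground-state region, as in Lemma 4, shows that this has probability at least

$$1+h\,\mathbb E\,g\cdot v(z)-Ch^2d_U^{2\sigma}.$$

Replace $z$ by $\zeta(S)$ and integrate by parts. This gives $\mathbb E\,g\cdot v=-\Lambda\mathbb E\langle Q_{\zeta^1}(\zeta^2)\rangle$.

Now take $t=1$ and use $2z(y-z)=y^2-z^2-(y-z)^2$. Integration by parts in $\sum_{b\in I}g_{bb}$ bounds the mean thermal variance of $[\zeta^2]_I$ by $m^{-1/2}/\Lambda$. Lemma 5 bounds the remaining term. Together they give $\Lambda\mathbb E\langle Q_{\zeta^1}(\zeta^2)\rangle\le CJm^{-\gamma}$. ∎

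**Marks.** Pass to a subsequence along which the law of $|\zeta_b|$ converges. Let $z_*\ge c_1$ be the top of its limiting support. Fix $\epsilon>0$ small in terms of $z_*$. Constants in $O(\epsilon)$ and $O(\sqrt\epsilon)$ depend only on $z_*$.

The events $|\zeta_b|\ge z_*-\epsilon/4$ have probability at least $c$. By stationarity and the second moment method, there is a bounded distance $b_0$ at which two of them occur together with probability at least $c$. Make $b_0$ constant along a further subsequence.

From here on $i,j$ label marks. *Mark* $i$ is the pair of blocks $(b,b')=(2b_0i-b_0,\,2b_0i)$. Here $1\le i\le N$, and $N$ is the largest power of two not exceeding $k/(2b_0)$. Put

$$g_i=g_{bb'},\qquad x_i(y)=(1+b_0)^{-\sigma}y_by_{b'},\qquad x_*=(1+b_0)^{-\sigma}z_*^2.$$

The two *sectors* of $i$ are given by the sign of $x_i$. We use three further definitions, with a constant $p_0>0$ chosen in Lemma 7.

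- A state $y$ is *firm* at $i$ if $|y_b|$ and $|y_{b'}|$ are within $\epsilon$ of $z_*$, and $|y|_I^2\ge p_0n$ for every dyadic interval $I$ of $n$ marks containing $i$.
- Mark $i$ is *$\theta$-critical* if, at some value $g_i=g_i^c\in[-1/\theta,1/\theta]$, both sectors contain ground states $y^+,y^-$ and every state of gap at most $\theta$ is firm at $i$. This event does not depend on $g_i$.
- The *group* $D_i$ of a critical mark consists of the marks at which $y^+$ and $y^-$ are both firm and lie in opposite sectors.

**Lemma 7.** *There are constants $p_0,\theta,p>0$ such that $N^{-1}\sum_i\mathbb P(i\text{ is }\theta\text{-critical})\ge p$.*

*Proof.* Let $Z_\pm$ be the partition function restricted to $|\zeta_b|,|\zeta_{b'}|\ge z_*-\epsilon/4$ and $\pm\zeta_b\zeta_{b'}>0$. Reversing the fields in $b$ and all bonds leaving $b$ exchanges $Z_+$ and $Z_-$. These Gaussians are independent of the vectors $e_b$ and have total variance $O(\Lambda^2)$. By Gaussian concentration, $|\log(Z_+/Z_-)|\le C\Lambda$ with probability as close to one as we wish.

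Hence, with probability at least $c$, each sector contains a state of gap at most some constant $A_1$, with both moduli at least $z_*-\epsilon/3$.

For any fixed $A$, with probability tending to one, all states of gap at most $A$ have both moduli at most $z_*+\epsilon/4$. Otherwise a bounded increase of $g_{bb}$ or $g_{b'b'}$ would give a ground state with modulus above $z_*+\epsilon/8$. Bounded Gaussian shifts preserve vanishing probabilities, so this would contradict the definition of $z_*$.

Increase $g_{bb}$ and $g_{b'b'}$ by $8(A_1+1)/(z_*\epsilon)$, and vary $g_i$ over a large fixed interval. Only states whose original gap is bounded matter. Suppose such a state has a modulus below $z_*-\epsilon$. Compared with either of the two states above, it has smaller $|x_i|$, and its $y_b^2+y_{b'}^2$ is smaller by at least $z_*\epsilon/7$. Its gap therefore exceeds 1 throughout the interval.

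The two ends of the interval favor opposite sectors. So at some $g_i^c$ the sectors tie, and all states of gap at most 1 have both moduli within $\epsilon$ of $z_*$. The diagonal shift is bounded, so this event also has probability at least $c$ without the shift.

Call $i$ *ready* if this event holds and $|g_i-g_i^c|\le1/8$. This has probability at least some $p_1>0$. With probability at least $p_1/2$, at least $p_1N/2$ marks are ready.

Discard the ready marks that lie in a dyadic interval whose fraction of ready marks is below $p_1/4$. Maximal such intervals are disjoint, so at most $p_1N/4$ marks are discarded. At the critical value of a remaining mark, a state of gap at most $1/4$ has gap at most 1 at the critical value of every ready mark. It is therefore firm at that remaining mark, with $p_0=p_1z_*^2/4$. ∎

**The pair model.** To study mark $i$ at its critical value, take all pairs of states from opposite sectors. Average their values, and their products $y_by_{b'}$, with the weights that make $x_i$ vanish. The resulting model does not depend on $g_i$. If $i$ is critical, its optimal pairs are exactly the pairs of ground states at $g_i^c$.

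Apply Lemma 4 to this model, for any chosen family of products. Let $y$ lie in sector $\pm$ and have gap $\Delta\le\theta$ at $g_i^c$. Compare the pairs $(y,y^\mp)$ and $(y^\pm,y^\mp)$. Their weights are $1/2+O(\epsilon)$ and their values differ by at most $\Delta$. On the event of Lemma 4, the chosen products therefore satisfy

$$y_by_{b'}=(1+\eta)\,y_b^\pm y_{b'}^\pm-\eta\,y_b^\mp y_{b'}^\mp+E_{bb'},\qquad\sum\frac{E_{bb'}^2}{(1+|b-b'|)^{2\sigma}}\le\frac{9\Delta}h.\tag{9}$$

Here $\eta=O(\epsilon)$ does not depend on $b,b'$. For the product defining $x_i$, the same identity holds with $E=0$.

## Results.—

Let $I_n(i)$ be the dyadic interval of $n$ marks containing $i$. We derive two incompatible estimates on $|D_i\cap I_n(i)|$.

**Proposition 8.** *For fixed $\theta$,*

$$N^{-1}\sum_i\mathbb E\big[|D_i\cap I_n(i)|\,;\ i\text{ is }\theta\text{-critical}\big]\le Cn^\sigma .$$

*Proof.* Use (9) for the products of all other marks, with $h=k^{-4}$. The failure probability is $O(k^{-3})$.

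For $|g_i-g_i^c|\le k^{-6}$, the Gibbs measure is concentrated on states whose gap at $g_i^c$ is at most $k^{-5}$. At the two ends of this interval it is concentrated on opposite sectors. The log ratio of the sector weights has derivative at most $2\Lambda$. So both weights are at least $1/4$ on a subinterval of length at least $c/\Lambda$.

On that subinterval, by (9), two replicas from opposite sectors differ by at least $c$ at every mark of $D_i$. The sum over $i\in I$ of the expectations in the statement is therefore at most $C\Lambda\mathbb E\langle|\zeta^1-\zeta^2|_I^4\rangle+1$. Lemma 5 bounds this by $Cn^{1+\sigma}$. ∎

Let $\mathsf G(n,s,p,\theta)$ be the statement

$$N^{-1}\sum_i\mathbb P\big(i\text{ is }\theta\text{-critical and }|D_i\cap I_n(i)|\ge s\big)\ge p .$$

**Proposition 9.** *Let $k^c\le n\le N$ be a power of two, and let $n_1$ be the least power of two with $n_1\ge n^\sigma$. Suppose $\mathsf G(n_1,s,p,\theta)$ holds with $\theta\le1$ fixed, $s\ge1$ and $p\ge(\log k)^{-C}$. Then for large $k$,*

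$$\mathsf G\big(n,\ (\log k)^{-C'}sn/n_1,\ (\log k)^{-C'},\ \theta/2\big)$$

*holds for some constant $C'$.*

The idea is that two groups of size $s$ at distance $n$ interact with strength $sn^{-\sigma}$. This is comparable to the energy of the cheapest such group among $n_1$ marks, and it forces groups to flip together.

*Proof. Step 1: parameters.* Call dyadic intervals of $n_1$ marks *tiles*. By pigeonholing we may increase $s$ so that, with average probability at least $\rho=p/(2\log_2k)$, a mark is critical and its group has between $s$ and $2s$ members in its tile. Proposition 8 gives $s\le Cn_1^\sigma/\rho$.

Choose in turn a power of two $m\asymp(C/\rho)^{1/\gamma}$ and the numbers

$$\delta=\frac{c\rho}{m^4},\qquad\rho_1=c\rho^2\delta^2,\qquad w=\frac{\delta s}{n_1},\qquad u_0=\frac{c\rho_1s}{n_1},\qquad\nu^2=\frac{\rho_1w}{n_1}.$$

The constant $C$ is taken large enough, and each $c$ small enough, for the estimates below. The quantities $m,1/\rho,1/\delta,1/\rho_1$ are bounded by powers of $\log k$, and $u_0\le w\to0$.

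Call dyadic intervals of $m$ marks *cells*. Call a state *low* if its gap is at most $C_*w$. The constant $C_*$ depends only on $x_*$, and absorbs all the $O(w)$ changes of values made below.

*Step 2: good marks.* Call a mark $i$ in tile $A$ *good* if three conditions hold:

- it is critical, with $s\le|D_i\cap A|\le2s$;
- $|g_i-g_i^c|\le w$;
- Lemma 4 holds in its pair model for all products within the cells of $A$, with $h=\rho/(24n_1m)$.

The last condition does not depend on $g_i$ and fails with probability at most $\rho/2$. So the average probability of being good is at least $c\rho w$.

For a good mark and a low state, (9) shows that $|E_{bb'}|\le\epsilon p_0$ in all but $Cm^2w/h\le\epsilon s/m$ cells of $A$.

It follows that **a tile has at most $2s$ good marks**. Indeed, let $i$ and $i'$ be good. The states $y^\pm$ of $i$ are firm and in opposite sectors at $s$ marks of the tile. By the preceding bound for $i'$, they cannot lie in the same sector of $i'$. They are also firm at $i'$, so $i'\in D_i$. The same argument applies if $i$ and $i'$ are good at two couplings whose values differ uniformly by $O(w)$.

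*Step 3: the signs of low states.* Products inside a cell do not determine the overall sign of that cell. To control it, apply Lemma 6 to each tile and its cells, with $h=C\delta m/n_1$. The failure probability is at most $C\delta m^{-\gamma}+n_1^{-\gamma}$. Discard the tiles where (8) fails. Each has at most $2s$ good marks, so by the choice of $m$ at least half of the expected good marks remain.

Consider pairs $(i,j)$ of remaining good marks that lie in different tiles $A,B$ of one dyadic interval of $n$ marks. By Cauchy–Schwarz, their expected number per interval is on average at least

$$c(\rho wn)^2-Cswn\ge c'(\rho wn)^2.\tag{10}$$

For each pair of tiles we may exclude an event of probability $C\rho_1$. The total loss is $C\rho_1s^2(n/n_1)^2$, which is a small part of (10).

In this way we require (8) on $U=A\cup B$, with single blocks as cells and $h=\rho_1/n_1$. For a low state, $\Delta/h=o(n_1)$. The ground state $z$ is firm at $i$, so $[z^4]_U\ge c$. Therefore $y^2=z^2+o(1)$ and $zy=tz^2+o(1)$ in mean square over $U$. It follows that $t=\pm1+o(1)$ and $|y\mp z|_U^2=o(n_1)$.

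When comparing low states, we multiply each by the sign that aligns it with $z$ on $U$. The minimizing $t$ in the cell version of (8) is then $1+o(1)$. That version gives $|y-z|_I^2\le\epsilon^2p_0m$ in all but $\epsilon s/m$ cells of each tile.

Call a cell *heavy* if $|z|_I^2\ge p_0m/4$. Multiply (9) by $z_{b'}$ and sum over a heavy cell that is not exceptional for $y$, $y^+$ or $y^-$. The three scalar products with $z$ all equal $|z|_I^2(1+O(\epsilon))$. Thus every low state $y$ in sector $\pm$ of $i$ satisfies

$$y_b=y_b^\pm+O(\epsilon)\tag{11}$$

on the heavy cells of $A$, apart from $O(\epsilon s)$ blocks. The same holds for $j$ on $B$.

*Step 4: a direction that can be recovered after shifting along it.* We want to shift $g$ in a direction that couples the two groups. To control the change of measure, we define this direction from auxiliary data that the shift leaves exactly unchanged.

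Make four copies of $g$. In two of them change $g_i$ by $\pm10w/x_*$, and in the other two do the same to $g_j$. In each copy add independent noise $\nu\xi_b$ to $g_{bb}$ for $b\in U$, with $\xi_b$ standard Gaussian. Call the four ground states $z^{i\pm},z^{j\pm}$.

Adding $2\nu\xi_b$ changes the standard deviation of $g_{bb}$ by at most $2\nu^2$. Hence

$$\mathbb E\max_y\Big[\pm\nu\sum_{b\in U}\xi_b(y_b^2-z_b^2)-\tfrac12\Delta(y)\Big]\le C\nu^2n_1=C\rho_1w.$$

We may therefore require all these maxima to be at most $w$. The four auxiliary states are then low and lie in the sectors indicated by their labels.

We also require (8) in each copy, on $U$ with single blocks as cells and $h=\rho_1/n_1$. To bound the loss, change variables by the shift of $g_i$. The density ratio is bounded, because $|g_i|\le1/\theta+1$. By Step 2, a shifted coupling arises from at most $2s$ good marks $i$, and each has at most $2s$ partners $j$. The noise changes the law of $g$ by at most $C\nu^2\sqrt{n_1}\le C\rho_1$ in total variation. The loss is again $C\rho_1s^2$ per pair of tiles.

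Let $\Omega_{ij}$ be the set of $(g,\xi)$ satisfying all these requirements. The sum of $\mathbb P(\Omega_{ij})$ per interval still obeys (10).

Align $z^{i-}$ with $z^{i+}$ on $U$. Let $\mathcal S_A$ consist of the first $\lceil s/2\rceil$ blocks $b$ of $A$ such that:

- $z_b^{i+}z_b^{i-}<0$;
- all four auxiliary states have modulus within $\sqrt\epsilon$ of $z_*$ at $b$;
- the cell $I$ of $b$ has $|z^{i+}|_I^2\ge p_0m/2$.

By Step 3, all but $O(\epsilon s)$ marks of $D_i\cap A$ supply such a block. Define $\mathcal S_B$ in the same way, and put

$$F(y)=z_*^{-2}\,\big[y\operatorname{sgn}z^{i+}\big]_{\mathcal S_A}\,\big[y\operatorname{sgn}z^{j+}\big]_{\mathcal S_B}.$$

This quadratic form depends only on the four auxiliary states, and $|F|\le z_*^{-2}$. By (11), there is a single sign $\vartheta$ such that all low states satisfy

$$F(y)=\vartheta\operatorname{sgn}x_i(y)\operatorname{sgn}x_j(y)+O(\sqrt\epsilon).\tag{12}$$

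We have $F=G_v$ for a vector $v$ with $|v|\le Cn^\sigma/s\le Cn_1/s$.

Regard $F$ as a symmetric matrix. For each auxiliary state $z'$, let $F'$ be the diagonal form with entries $(Fz')_b/z_b'$ on $\mathcal S_A\cup\mathcal S_B$. These entries are $O(1/s)$, and $(F-F')z'=0$. Consequently

$$|(F-F')(y)|\le\frac Cs\min_t|y-tz'|_{\mathcal S_A\cup\mathcal S_B}^2\le\frac Cs\,Q_{z'}(y).\tag{13}$$

For $|u|\le u_0$, define the map $\mathcal T_u$ by adding $uv$ to $g$ and subtracting the diagonal of $uF'/\nu$ from the noise of each copy. The values in that copy change by $u(F-F')$. By (8), (13) and the choice of $u_0$, its ground state does not change.

The direction of the shift can therefore be read off from the image, so **$\mathcal T_u$ is injective on $\Omega_{ij}$**. It is a piecewise translation by vectors of length at most

$$Cu_0\Big(\frac{n_1}s+\frac1{\nu\sqrt s}\Big)\le1 .$$

For each point of $\Omega_{ij}$, on at least one of the intervals $[0,u_0]$ and $[-u_0,0]$ the Gaussian density at the image is at least $e^{-1/2}$ times that at the point. Call this interval *favorable*.

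*Step 5: joint flips.* Fix a point of $\Omega_{ij}$. Study the pair model of $i$ as $u$ varies and $g_j$ moves by at most $11w/x_*$. All values change by $O(w)$. So $i$ remains $\theta/2$-critical, $g_i^c$ moves by $O(w)$, and optimal pairs consist of low states.

Call a pair of low states *crossed* if they lie in opposite sectors of $j$. Otherwise give the pair type $+$ or $-$, according to their common sector. By (12), the derivatives of the value of a pair are as follows.

| Pair | Derivative in $g_j$ | Modulus of derivative in $u$ |
|---|---|---|
| type $\pm$ | $\pm x_*(1+O(\epsilon))$ | $O(\sqrt\epsilon)$ |
| crossed | $x_*O(\epsilon)$ | $1+O(\sqrt\epsilon)$ |

Initially some crossed pair has value within $2w$ of that of $z$. To see this, take $z$ and, for each of $i$ and $j$, its critical state in the sector opposite to $z$. Two of these three states lie in opposite sectors of both marks.

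Set $u$ at the midpoint of the favorable interval. After raising $g_j$ by $10w/x_*$, this crossed pair beats every pair of type $-$. After lowering $g_j$ by the same amount, it beats every pair of type $+$.

If pairs of both types are optimal at once, then all four of their states are ground states at $g_i^c$, and a crossed pair is optimal too. By connectedness, a crossed pair is therefore optimal at some intermediate value $g_j^*$.

Now move $u$ by an amount between $u_0/4$ and $u_0/2$, in the direction that raises the value of this pair. By the table, it then beats every uncrossed pair whenever $|g_j-g_j^*|\le u_0/20$. At all these points $j\in D_i$.

*Step 6: counting.* Apply Lemma 4 to the $x$-variables of the whole interval $I_n(i)$, with $h=\rho_1/n$. Include its conclusion in the definition of $\Omega_{ij}$, which preserves (10). The groups produced in Step 5 then satisfy

$$|D_i\cap I_n(i)|\le s_+:=Cwn/\rho_1.$$

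Let $\mathcal C_{ij}$ be the event that $i$ is $\theta/2$-critical, $j\in D_i$, and this size bound holds. Let $\mathcal J_{ij}$ be the set of $g$ with $|g_j|\le1/\theta+1$ that have the following property. There is a set of values $g_j'$, of length at least $u_0/10$ and within $Cw$ of $g_j$, at which $\mathcal C_{ij}$ holds and $|g_i^c-g_i|\le Cw$.

By Step 5, $\mathcal T_u$ sends each point of $\Omega_{ij}$ into $\mathcal J_{ij}$ for a set of favorable $u$ of length $u_0/4$. Injectivity and integration over $u$ give $\mathbb P(\mathcal J_{ij})\ge c\,\mathbb P(\Omega_{ij})$.

Fix all coordinates except $g_i$ and $g_j$. Each value $g_j'$ serves only points $(g_i,g_j)$ in a square of side $Cw$, and the Gaussian density at $g_j'$ is bounded below. Fubini's theorem gives $u_0\,\mathbb P(\mathcal J_{ij})\le Cw^2\,\mathbb P(\mathcal C_{ij})$.

Sum over pairs and use (10):

$$N^{-1}\sum_i\sum_{j\in I_n(i)}\mathbb P(\mathcal C_{ij})\ge c\rho^2u_0n .$$

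The left side is the mean of $|D_i\cap I_n(i)|$ on the event that $i$ is $\theta/2$-critical and this size is at most $s_+$. Both $c\rho^2u_0n$ and $s_+$ equal $sn/n_1$ up to powers of $\log k$. A variable in $[0,s_+]$ with mean $M$ exceeds $M/2$ with probability at least $M/(2s_+)$. This proves the proposition. ∎

**Theorem.** *Let $1/2<\sigma<1$ and $T>0$. There is no sequence of sizes along which $|q|$ converges in probability to a nonzero constant. Equivalently, along any sequence with $\liminf\mathbb E\langle q^2\rangle>0$, the variances of $|q|$ and of $q^2$ under $\mathbb E\langle\cdot\rangle$ have positive lower limits.*

*Proof.* Assume (RS), and fix an integer $d$ with $\sigma^d<1-\sigma$. By Lemma 7, $\mathsf G(n,1,p,\theta)$ holds at every scale. Start at a scale of order $N^{\sigma^d}$ and apply Proposition 9 $d$ times, ending at $n=N$. The mean group size is then at least

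$$N^{1-\sigma^d}(\log N)^{-C}.$$

Proposition 8 bounds it by $CN^\sigma$. Since $1-\sigma^d>\sigma$, this is a contradiction for large $N$. The second formulation follows by passing to subsequences. ∎

We turn to the components of phase space in the original model. In any subsequential limit, the Dovbysh–Sudakov representation gives $q_{ab}^2=h_a\cdot h_b$ for $a\ne b$, where the $h_a$ are sampled from a random measure $\mathcal G$ on a Hilbert space. The points of its support are the components that the overlap distinguishes, with spin-reversed states identified.

**Corollary.** *In every such limit with $\mathbb E\langle q^2\rangle>0$,*

$$\mathbb E\big[\langle q^4\rangle-\langle q^2\rangle^2\big]=\tfrac23\operatorname{Var}(q^2)>0,$$

*and the support of $\mathcal G$ is infinite with positive probability.*

*Proof.* The deduction from the theorem uses known arguments. Let $X(S)$ be the contribution of the windows of length $L$ to the Gibbs exponent. Up to an additive constant its covariance is $\lambda_Lq^2$, with $\lambda_L\asymp L^{2\gamma}$.

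As in Ref. [12], condition the disorder on $S^1$. The conditional law is strongly log-concave, so the Brascamp–Lieb inequality bounds the conditional variance of $X(S^1)$ by $\lambda_L$. By gauge invariance, the conditional mean does not depend on $S^1$.

Integration by parts then gives the Ghirlanda–Guerra identities [13] for any bounded function $F$ of $n$ replicas:

$$n\,\mathbb E\langle Fq_{1,n+1}^2\rangle=\mathbb E\langle F\rangle\,\mathbb E\langle q^2\rangle+\sum_{a=2}^n\mathbb E\langle Fq_{1a}^2\rangle+O(\lambda_L^{-1/2}).$$

The cases $n=2,3$ give the factor $2/3$, and the theorem gives positivity. In particular, with positive probability $\mathcal G$ is not a point mass.

The same identities hold when $\lambda_L$ is increased by any $t\ge0$, and they make the $t$-derivative of $\mathbb E\langle F\rangle$ tend to zero. So the law of $\mathcal G$, up to isometry, is invariant under reweighting by $\exp(\sqrt t\,\xi(h)-t|h|^2/2)$, where $\xi$ is an isonormal Gaussian field.

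This reweighting preserves the support. As $t\to\infty$ it drives any finitely supported measure to a point mass. Hence the support is almost surely a single point or infinite, a dichotomy known from Arguin and Chatterjee [14]. The corollary follows. ∎

## Summary and discussion.—

For $1/2<\sigma<1$, the zero-field power-law chain has only two possibilities at each temperature: either the overlap tends to zero, or replica symmetry is broken. The droplet and chaotic-pairs pictures fail everywhere in the ordered phase, including arbitrarily close to its boundary. This extends the zero-field RSB of Ref. [8] from a neighborhood of $T=0$ to the largest possible set of temperatures. It also shows that, wherever the chain orders, no fixed number of components describes its phase space, as the simulations of Ref. [5] suggested.

The proof gives no explicit lower bound on the variance of the overlap, and it does not show that the ordered temperatures form an interval. We do not prove ultrametricity or determine the shape of $P(q)$. Zero field is essential in Lemma 7, where reversing a block must cost no more than its coupling to the other blocks.
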